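# On the two-phase problem for harmonic measure under a lower Ricci curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the harmonic measures of two disjoint domains in an $\mathrm{RCD}(K,N)$ space of essential dimension $n$ are mutually singular outside an $(n-1)$-rectifiable set, on which both are equivalent to $\mathcal H^{n-1}$. This settles Bishop's two-phase problem for arbitrary domains in Ricci limit spaces and Alexandrov spaces, extending the Euclidean theorem of Azzam, Mourgoglou, Tolsa & Volberg. The proof replaces singular integrals by a monotonicity formula along the heat flow and Bochner's inequality.

## 1. Intro

### 1.1. The non-smooth setting and new results

This article concerns the set on which the harmonic measures of two disjoint domains are mutually absolutely continuous. In Euclidean space this set is a rectifiable hypersurface, up to a null set. That was conjectured by Bishop and proved using Riesz transforms; Section 1.2 recounts the history. We show that it remains true when the ambient space is only known to have Ricci curvature bounded below.

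Let $(X,d,m)$ be an $\mathrm{RCD}(K,N)$ space with $N<\infty$ and $\operatorname{supp}m=X$. Examples include finite-dimensional Alexandrov spaces, convex domains with reflecting boundary, and measured Gromov–Hausdorff limits of $N$-manifolds with $\mathrm{Ric}\ge K$, collapsed or not. There is an integer $n\le N$, the *essential dimension*, such that the tangent space is $\mathbb R^n$ at $m$-a.e. point [BS].

A *domain* is a nonempty connected open set. Its harmonic measure, defined in Section 2.3, is the exit distribution of Brownian motion. A set is *$(n-1)$-rectifiable* if it is covered by countably many bi-Lipschitz images of subsets of $\mathbb R^{n-1}$. We prove the following decomposition.

**Theorem 1.1.** *Let $\Omega^\pm\subset X$ be disjoint domains, with harmonic measures $\omega^\pm$ and poles $x^\pm\in\Omega^\pm$. There are Borel sets $G,S$ with $\partial\Omega^+\cap\partial\Omega^-=G\sqcup S$ such that*

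- (i) *$G$ is $(n-1)$-rectifiable, and $\omega^+\ll\omega^-\ll\mathcal H^{n-1}\ll\omega^+$ on $G$;*
- (ii) *at each point of $G$, every blow-up of $(X,\Omega^+,\Omega^-)$ is $\mathbb R^n$ with two complementary half-spaces;*
- (iii) *$\omega^+\perp\omega^-$ on $S$.*

Blow-ups are taken in the pointed measured Gromov–Hausdorff sense, with $L^1_{\rm loc}$ convergence of sets. No regularity or capacity density condition is imposed on the domains.

**Corollary 1.2.** *If $\omega^+\ll\omega^-\ll\omega^+$ on a Borel set $E$, then $E$ has an $(n-1)$-rectifiable subset of full $\omega^\pm$-measure on which $\omega^\pm$ are equivalent to $\mathcal H^{n-1}$. The harmonic measures of three pairwise disjoint domains are never mutually absolutely continuous on a set of positive measure.*

**Remark 1.3.** Doubling and a Poincaré inequality are not enough. Three half-planes glued along a line violate the second assertion of the corollary. Also, pushing the Laplacian forward by a quasiconformal map that takes a line to a snowflake gives a uniformly elliptic operator whose two elliptic measures agree on a purely unrectifiable curve.

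### 1.2. Background and history of the two-phase problem

In the plane, the problem was solved by Bishop, Carleson, Garnett & Jones for Jordan domains [BCGJ] and by Bishop in general [Bi1]. Bishop then conjectured the analogue in $\mathbb R^n$ [Bi2]. For two-sided NTA domains, Kenig, Preiss & Toro [KPT] obtained flat tangent measures and dimension $n-1$. They combined Preiss' theory of tangent measures with the Alt–Caffarelli–Friedman (ACF) formula [ACF]. Rectifiability was proved in [AMT] under a capacity density condition, and then in full.

**Theorem 1.4** ([AMTV]). *Let $\Omega^\pm\subset\mathbb R^n$, $n\ge3$, be disjoint domains, and suppose $\omega^+\ll\omega^-\ll\omega^+$ on $E$. Then $E$ has an $(n-1)$-rectifiable subset of full measure on which $\omega^\pm$ are equivalent to $\mathcal H^{n-1}$.*

The Euclidean statement about three domains is due to Tsirelson [Ts]; see also [TV].

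Theorem 1.4 rests on a rectifiability criterion for the Riesz transform [GT]. By way of layer potentials, it has been extended to Hölder coefficients [Pu] and to coefficients of Dini mean oscillation type [MMP]. For rougher coefficients, flat tangents and dimension estimates were obtained by Azzam & Mourgoglou [AzM] for one operator, and by Goering & Skorobogatova [GS] for two.

These results all compare the operator with a constant coefficient one in a chart. On an RCD space the singular set may be dense, and in the collapsed case $m$ need not be Ahlfors regular. Work on free boundaries under lower curvature bounds has dealt with the one-phase Bernoulli problem [CZZ] and with ACF formulas on cones [Li] and surfaces [Ho]. To our knowledge, Theorem 1.1 is new already for Alexandrov spaces and non-collapsed Ricci limit spaces.

### 1.3. Overview of the proof and structure of the article

We work with Green potentials $u^\pm$ of $\Omega^\pm$ and the quantity
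$$\Theta(z,r)=r^{-1}\Big(\sup_{B(z,r)}u^+\,\sup_{B(z,r)}u^-\Big)^{1/2}.$$
After the preliminaries of Section 2, there are three steps.

1. In Section 3 we show that $\Theta(z,\cdot)$ is almost increasing. This is a version of Caffarelli's parabolic monotonicity formula [Ca], proved along the lines of Beckner, Kenig & Pipher (see [CS, Chapter 12]). As in [KPT], it yields an upper bound at two-phase points.

2. In Section 4 we show that $\Theta(z,r)$ does not tend to zero at almost any two-phase point. This is the main step. A touching ball gives a long range of scales on which $u^+$ grows linearly. On that range, a regularization of $|\nabla u^+|^2$ would be bounded, almost subharmonic, and zero on most of the boundary, which is impossible.

3. In Section 5 we build sets of finite perimeter that agree infinitesimally with $\Omega^+$ at two-phase points. Section 6 then concludes using De Giorgi's theorem for RCD spaces.

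The closest precedent for Step 2 is the theorem of Lloret & Tolsa [LT] that, in $\mathbb R^n$, a vanishing density ratio of harmonic measure is a.e. not almost increasing. Their proof uses Riesz transforms and a touching point. A touching ball also serves in [GS] to produce a flat tangent. For earlier use of the subharmonicity of the gradient in non-variational free boundary problems, see [LV].

## 2. Preliminaries

### 2.1. Notation and conventions

Balls are open. Integrals are taken against $m$ unless indicated, $(f)_B$ is the mean of $f$ on $B$, and suprema are essential suprema. The largest measure below both $\lambda$ and $\mu$ is $\lambda\wedge\mu$.

The space $W^{1,2}_0(D)$ is the closure of $\mathrm{Lip}_c(D)$, and its elements are extended by zero. It contains every $f\in W^{1,2}(X)$ with $0\le f\le g$ for some $g\in W_0^{1,2}(D)$. The statement $\Delta f=\mu$ in $D$ means that $-\int\nabla f\cdot\nabla\phi=\int\phi\,d\mu$ for all $\phi\in\mathrm{Lip}_c(D)$.

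We write $\mathcal H^h$ for the Hausdorff measure built from the gauge $m(B(x,r))/r$. The essential boundary $\partial^*A$ consists of the points where both $A$ and $X\setminus A$ have positive upper density.

### 2.2. RCD spaces

Enlarging $N$, decreasing $K$ and multiplying $d$ by a large constant, we may arrange the following.

**Assumption 2.1.** $-1\le K\le0$, $1<N<\infty$, and $\operatorname{diam}X\ge10^4$.

Constants $c,C>0$ depend only on $N$ unless stated otherwise. We use the following known facts, in which $B$ is a ball of radius $r\le100$.

**(F1)** $X$ is proper and geodesic, and doubling and Poincaré inequalities hold at these scales [St, Ra]. Hence the De Giorgi–Moser theory applies [BB]. In particular, Harnack's inequality holds, and $\sup_Bf\le C(f)_{2B}$ for $f\ge0$ subharmonic in $2B$. The solution $\tau\in W_0^{1,2}(B)$ of $-\Delta\tau=1$ satisfies $0\le\tau\le Cr^2$.

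**(F2)** If $h$ is harmonic in $2B$, then $\sup_B|\nabla h|\le Cr^{-1}(|h|)_{2B}$. Moreover $|\nabla h|^2\in W^{1,2}_{\rm loc}$ and $\Delta|\nabla h|^2\ge2K|\nabla h|^2$ [Ji], [ZZ, Section 3]. An essential bound on $|\nabla h|$ in an open set bounds the local Lipschitz constant of $h$ there [AGS].

**(F3)** There is $\zeta\in\mathrm{Lip}_c(2B)$ with $0\le\zeta\le1$, $\zeta=1$ on $B$, and $r|\nabla\zeta|+r^2|\Delta\zeta|\le C$ [MN, Lemma 3.1].

**(F4)** For $d_x=d(x,\cdot)$, we have $|\nabla d_x|=1$ a.e., and $\Delta d_x\le C/d_x$ in $B(x,100)\setminus\{x\}$ [Gi].

**(F5)** The heat semigroup $P_t=e^{t\Delta}$ preserves constants, and $|\nabla P_tf|\le e^{-Kt}P_t|\nabla f|$ [Sa]. For $t\le1$ its kernel satisfies [JLZ]
$$p_t(x,y)\ge\frac{c\,e^{-d(x,y)^2/3t}}{m(B(x,\sqrt t))},\qquad p_t(x,y)+\sqrt t\,|\nabla_yp_t(x,y)|\le\frac{C\,e^{-d(x,y)^2/5t}}{m(B(x,\sqrt t))}.$$

We also need De Giorgi's theorem in this setting.

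**Theorem 2.2** ([Am, Theorem 5.3], [BPS1, Theorems 3.2, 4.1], [BPS2], [ABP, Theorem 3.4]). *Let $A\subset X$ have finite perimeter. There is an $(n-1)$-rectifiable Borel set $\mathcal FA\subset\partial^*A$ with $\mathcal H^h(\partial^*A\setminus\mathcal FA)=0$. On $\mathcal FA$, the measures $\mathcal H^h$ and $\mathcal H^{n-1}$ are $\sigma$-finite and mutually absolutely continuous. At each point of $\mathcal FA$, the only blow-up of $(X,A)$ is $\mathbb R^n$ with a half-space.*

### 2.3. Harmonic measure background

Let $D$ be bounded and open, with $m(X\setminus D)>0$. For $f\in W^{1,2}(X)$, let $H^Df$ be the function in $f+W_0^{1,2}(D)$ that is harmonic in $D$. The harmonic measure $\omega_D^x$ is the probability measure on $\partial D$ with $H^D\phi(x)=\int\phi\,d\omega_D^x$ for all $\phi\in\mathrm{Lip}_c(X)$.

For an unbounded domain $\Omega$, let $\Omega_k$ be the component of $\Omega\cap B(x,k)$ containing $x$. Then $\omega_\Omega^x$ is the increasing limit of the restrictions of $\omega^x_{\Omega_k}$ to $\partial\Omega\cap B(x,k)$. Except in Sections 3 and 6, we work under the following assumption.

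**Assumption 2.3.** Assumption 2.1 holds, $\Omega^\pm$ are disjoint bounded domains, and $B(x^\pm,10^4)\subset\Omega^\pm$. We put $\Gamma=\partial\Omega^+\cap\partial\Omega^-$.

Let $u^\pm\in W_0^{1,2}(\Omega^\pm)$ solve $-\Delta u^\pm=\mathbf 1_{B(x^\pm,1)}$ in $\Omega^\pm$. These functions are bounded and nonnegative, and continuous in $\Omega^\pm$. Set
$$\mu^\pm=\int_{B(x^\pm,1)}\omega^x_{\Omega^\pm}\,dm(x),\qquad \mu_0=\mu^+\wedge\mu^-,\qquad M^\pm(x,r)=\sup_{B(x,r)}u^\pm .$$
By Harnack's inequality, $\mu^\pm$ is comparable to $\omega^\pm$. Testing the equation with $\phi-H^{\Omega^\pm}\phi$ gives
$$\Delta u^\pm=\mu^\pm-\mathbf 1_{B(x^\pm,1)}m\quad\text{in }X.\tag{2.1}$$
Thus $u^\pm$ are subharmonic in the $10^3$-neighborhood of $\Gamma$, and $u^+u^-=0$.

**Lemma 2.4.** *(a) Let $B$ have radius $r\le10$ and center within distance $100$ of $\Gamma$. Then $u^\pm\le H^Bu^\pm\le\sup_Bu^\pm$ in $B$, and*
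$$\int_B(H^Bu^\pm-u^\pm)\le Cr^2\mu^\pm(B),\qquad r^2\mu^\pm(B)\le C\,m(B)\sup_{2B}u^\pm.$$
*(b) For $\mu^\pm$-a.e. $z$, we have $M^\pm(z,r)\to0$ as $r\to0$.*

*Proof.* We drop the signs. The pointwise bounds in (a) are the comparison principle. With $\tau$ as in (F1),
$$\int_B(H^Bu-u)=-\int\nabla\tau\cdot\nabla u\le\|\tau\|_\infty\,\mu(B).$$
With $\zeta$ as in (F3), $\mu(B)\le\int u\,\Delta\zeta$. This proves (a).

For (b), (F1) and (F5) give $M(z,\sqrt t)\le CP_tu(z)$ for $z\in\partial\Omega$. By (2.1), as $t\to0$,
$$\int P_tu\,d\mu=\int_{B(x,1)}P_tu-\int\nabla u\cdot\nabla P_tu\longrightarrow\int_{B(x,1)}u-\int|\nabla u|^2=0.$$
Since $M(z,\cdot)$ is monotone, (b) follows. ∎

**Lemma 2.5.** *Let $D$ be an open subset of a ball $B$. Let $0\le w\in W^{1,2}_{\rm loc}(X)$ satisfy $\phi w\in W_0^{1,2}(D)$ for all $\phi\in\mathrm{Lip}_c(B)$. Suppose $\Delta w=f$ in $D$, with $f\ge0$ bounded. Then*
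$$\int\nabla w\cdot\nabla h\le-\int_{D\cap\{w>0\}}fh\qquad\text{for all }0\le h\in W_0^{1,2}(B).$$

*Proof.* By density we may take $h\in\mathrm{Lip}_c(B)$. Test the equation with $h\min(1,w/s)\in W_0^{1,2}(D)$, discard the nonnegative term $s^{-1}\int_{\{w<s\}}h|\nabla w|^2$, and let $s\to0$. ∎

### 2.4. Densities and Whitney balls

The Besicovitch covering theorem is not available, and we use a standard substitute.

**Lemma 2.6.** *Let $\lambda,\mu$ be finite Borel measures. For $\mu$-a.e. $z$,*
$$\sup_{r\le1}\frac{\lambda(B(z,r))}{\mu(B(z,5r))}<\infty,\qquad\limsup_{r\to0}\frac{\mu(B(z,r))}{m(B(z,r))}>0.$$
*If $\lambda\perp\mu$, the first ratio tends to $0$ as $r\to0$ for $\mu$-a.e. $z$.*

*Proof.* By the $5r$-covering theorem, the set where the supremum exceeds $t$ has $\mu$-measure at most $\lambda(X)/t$. If $\lambda\perp\mu$, apply this after removing from $\lambda$ a compact $\mu$-null set carrying almost all of its mass.

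For the second assertion, let $Y$ be a bounded set on which $\mu(B(z,r))\le\varepsilon m(B(z,r))$ for all $r\le r_0$. Covering $Y$ by balls of bounded overlap gives $\mu(Y)\le C\varepsilon\,m(\{\operatorname{dist}(\cdot,Y)<1\})$. Take the increasing union as $r_0\to0$, and then let $\varepsilon\to0$. ∎

Given a nonempty compact set $F$, put $\rho=\operatorname{dist}(\cdot,F)$. Cover $\{0<\rho\le10\}$ by balls $B_j=B(x_j,r_j)$ centered in this set, with $r_j=\rho(x_j)/100$ and the balls $\frac15B_j$ disjoint. The balls $20B_j$ miss $F$ and have bounded overlap. If $2B_j\cap2B_k\ne\emptyset$, then
$$r_j\le1.05\,r_k,\qquad B_j\subset8B_k,\qquad4B_k\subset10B_j\subset20B_k.\tag{2.2}$$
Dividing the cutoffs in (F3) by their sum gives a partition of unity $\{\eta_j\}$ on $\{0<\rho<10\}$. We only use indices with $\rho(x_j)\le5$. For these, $\operatorname{supp}\eta_j\subset2B_j$ and $r_j|\nabla\eta_j|+r_j^2|\Delta\eta_j|\le C$.

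## 3. A monotonicity formula along the heat flow

Only Assumption 2.1 is needed in this section. Fix $z\in X$. For $0<t\le1$, put
$$\nu_t=p_t(z,\cdot)\,m,\qquad\sigma_t^2=2\int_0^te^{-2Ks}\,ds\le2te^{2t},\qquad\mathcal R_t(f)=\frac{\int|\nabla f|^2\,d\nu_t}{\int f^2\,d\nu_t}.$$
Let $\gamma$ be the standard Gaussian measure on $\mathbb R$, with density $\varphi$. Define $I$ on $[0,1]$ by $I(\gamma((s,\infty)))=\varphi(s)$, so that $II''=-1$.

The next inequality is due to Bakry & Ledoux [BL], and to Ambrosio & Mondino [AmM] for RCD spaces of finite measure. To cover infinite measure, we include the argument of Barthe & Maurey [BM].

**Lemma 3.1.** *If $f\in\mathrm{Lip}_c(X)$ and $0\le f\le1$, then*
$$I\Big(\int f\,d\nu_t\Big)\le\int I(f)\,d\nu_t+\sigma_t\int|\nabla f|\,d\nu_t.$$

*Proof.* Let $f_\varepsilon=\varepsilon+(1-2\varepsilon)f$. For $0\le s\le t$, set
$$U=P_{t-s}f_\varepsilon,\quad V=P_{t-s}|\nabla f_\varepsilon|,\quad\alpha=2\int_0^se^{-2K(t-s')}ds',\quad J=\sqrt{I(U)^2+\alpha V^2}.$$
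Both $U$ and $V$ are annihilated by $\partial_s+\Delta$. The chain rule and (F5) give
$$(\partial_s+\Delta)J=\frac{e^{-2K(t-s)}V^2-|\nabla U|^2}{J}+\frac{\alpha}{J^3}\,\big|V I'(U)\nabla U-I(U)\nabla V\big|^2\ge0.$$
This computation is valid weakly. Indeed, $\varepsilon\le U\le1-\varepsilon$, and for $s<t$ the functions $U-\varepsilon$ and $V$ are bounded and belong to the domain of $\Delta$.

Testing with $P_s\phi$ for $0\le\phi\in\mathrm{Lip}_c(X)$ shows that $P_sJ$ is nondecreasing in $s$. Hence
$$I(P_tf_\varepsilon)\le P_t\big(I(f_\varepsilon)+\sigma_t|\nabla f_\varepsilon|\big).$$
Both sides are continuous, so we may evaluate at $z$ and let $\varepsilon\to0$. ∎

Let $\Lambda(s)$ be the first Dirichlet eigenvalue of $-\partial_x^2+x\partial_x$ on $(s,\infty)$ in $L^2(\gamma)$. This function is continuous and strictly increasing, and $\Lambda(0)=1$. It is also convex. Indeed, the operator is conjugate to $-\partial_x^2+x^2/4-1/2$, and for a convex potential the first eigenvalue is convex under Minkowski combinations of convex sets [BrL, Section 6].

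**Lemma 3.2.** *Let $f_1,f_2\in W^{1,2}(X)$ be nonnegative and nonzero, with $f_1f_2=0$. If $\nu_t(\{f_1=f_2=0\})\ge\theta\ge0$, then*
$$\mathcal R_t(f_1)+\mathcal R_t(f_2)\ge2\Lambda(\theta)/\sigma_t^2.$$

*Proof.* We first show, by Ehrhard's symmetrization [Eh], that for nonzero $f\ge0$,
$$\nu_t(\{f>0\})\le\gamma((s,\infty))\quad\Longrightarrow\quad\sigma_t^2\,\mathcal R_t(f)\ge\Lambda(s).\tag{3.1}$$
Suppose $f\in\mathrm{Lip}_c(X)$. For $0\le a<\max f$, define $x(a)$ by $\gamma((x(a),\infty))=\nu_t(\{f>a\})$, and put $Q(a)=\int_{\{f\le a\}}|\nabla f|^2d\nu_t$. Applying Lemma 3.1 to $\min(1,(f-a)^+/\varepsilon)$ gives
$$\varphi(x(a))\le\sigma_t\liminf_{\varepsilon\to0}\frac1\varepsilon\int_{\{a<f<a+\varepsilon\}}|\nabla f|\,d\nu_t.$$
For a.e. $a$, it follows that $x'(a)\ge1/(\sigma_t\operatorname{Lip}f)$ and, by Cauchy–Schwarz, that $\sigma_t^2Q'(a)\ge\varphi(x(a))/x'(a)$.

The generalized inverse $f^*$ of $x(\cdot)$ is therefore Lipschitz. It vanishes on $(-\infty,s]$, and its distribution under $\gamma$ is that of $f$ under $\nu_t$. Thus
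$$\sigma_t^2\int|\nabla f|^2d\nu_t\ge\int\frac{\varphi(x(a))}{x'(a)}\,da=\int|(f^*)'|^2d\gamma\ge\Lambda(s)\int f^2d\nu_t.$$

For general $f$, take $g_k\in\mathrm{Lip}_c(X)$ converging to $f$ in $W^{1,2}$. Given $\delta>0$ and $s'<s$, the functions $(g_k-\delta)^+$ satisfy the hypothesis of (3.1) with $s'$ when $k$ is large. Let $k\to\infty$, then $\delta\to0$ and $s'\to s$.

Finally, define $s_i$ by $\gamma((s_i,\infty))=\nu_t(\{f_i>0\})$. Then $-s_2\le s_1$ and $\gamma((-s_2,s_1))\ge\theta$, so $s_1+s_2\ge2\theta$. The lemma follows from (3.1) and the convexity and monotonicity of $\Lambda$. ∎

**Proposition 3.3.** *Let $w_1,w_2\ge0$ be bounded and subharmonic in $B(z,R)$, where $R\le1$, and suppose $w_1w_2=0$. Put $M_i(r)=\sup_{B(z,r)}w_i$.*

*(a) For $0<r\le R$, we have $M_1(r)M_2(r)/r^2\le CM_1(R)M_2(R)/R^2$.*

*(b) Suppose $\liminf_{r\to0}M_i(r)/r>0$ for $i=1,2$. Then there is $\eta>0$ such that $\sup_{B(x,r)}(w_1+w_2)\ge\eta r$ for all small $r$ and all $x\in B(z,200r)$.*

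*Proof.* By scaling, assume $R=M_i(1)=1$. Take a Lipschitz cutoff $\zeta$ that equals $1$ on $B(z,1/2)$ and is supported in $B(z,3/4)$. Put
$$f_i=\zeta w_i,\qquad a_i(t)=\int f_i^2\,d\nu_t,\qquad\Phi(t)=\frac{a_1(t)a_2(t)}{t^2}.$$
We may assume $f_1,f_2\ne0$. Then $0<a_i\le1$, and (F1) and (F5) give
$$a_i(r^2)\ge cM_i(r)^2\qquad\text{for }r\le1/4.\tag{3.2}$$
Writing $p=p_t(z,\cdot)$, we have $a_i'=2\int|\nabla f_i|^2p-2\int\nabla f_i\cdot\nabla(f_ip)$. Moreover,
$$\int\nabla f_i\cdot\nabla(f_ip)=\int\nabla w_i\cdot\nabla(\zeta^2w_ip)+\int w_i^2\big(|\nabla\zeta|^2p+\zeta\nabla\zeta\cdot\nabla p\big)\le Ce^{-c/t},$$
by subharmonicity, (F5) and doubling. Since $1/a_i\le1/(t^2\Phi)$, this yields
$$\frac{\Phi'}{\Phi}\ge2\big(\mathcal R_t(f_1)+\mathcal R_t(f_2)\big)-\frac2t-\frac C\Phi.\tag{3.3}$$
Now $4/\sigma_t^2\ge2/t-4$, so Lemma 3.2 with $\theta=0$ gives $\Phi'\ge-4\Phi-C$. Thus $e^{4t}(\Phi+C/4)$ is nondecreasing. In particular, $\Phi\le C$ on $(0,1]$, and $\Phi(0+)$ exists. With (3.2) this proves (a), the case $r>1/4$ being trivial.

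In case (b), there is $\kappa>0$ with $a_i(t)\ge\kappa t$ for small $t$, so $\Phi(0+)>0$. Suppose $w_1+w_2\le\eta r$ on $B(x,r)$, where $x\in B(z,200r)$ and $r$ is small.

For $t\in[r^2,2r^2]$, (F5) gives $\nu_t(B(x,r))\ge\theta=\theta(N)>0$. The functions $(f_i-\eta r)^+$ vanish on $B(x,r)$, and their $L^2(\nu_t)$ norms are at least $(1-\eta/\sqrt\kappa)\sqrt{a_i(t)}$. Applying Lemma 3.2 to them, with $\eta$ small in terms of $\kappa$ and $N$, gives
$$\mathcal R_t(f_1)+\mathcal R_t(f_2)\ge2(1+\beta)/\sigma_t^2,\qquad\beta=\tfrac12(\Lambda(\theta)-1)>0.$$
By (3.3), $\Phi(2r^2)\ge4^\beta e^{-C_\kappa r^2}\Phi(r^2)$. This fails for small $r$, since $0<\Phi(0+)<\infty$. ∎

## 4. Linear growth of the Green potentials

We return to Assumption 2.3. For $z\in\Gamma$, put $\Theta(z,r)=\sqrt{M^+(z,r)M^-(z,r)}/r$. Proposition 3.3(a) says that
$$\Theta(z,r)\le C\,\Theta(z,R)\qquad\text{for }0<r\le R\le1.\tag{4.1}$$
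For $L\in\mathbb N$, let $Z_L$ be the set of $z\in\Gamma$ such that, for both choices of sign,
$$M^\pm(z,0+)=0\quad\text{and}\quad\mu^\pm(B(z,r))\le L\,\mu^\mp(B(z,5r))\ \text{ for all }r\le1.$$
By Lemmas 2.4(b) and 2.6, $\mu_0$ is concentrated on $\bigcup_LZ_L$. In this section, constants may also depend on $L$.

### 4.1. The upper bound

**Lemma 4.1.** *If $z\in Z_L$ and $0<20r\le R\le1$, then*
$$M^\pm(z,r)+\frac{r^2\mu^\pm(B(z,r))}{m(B(z,r))}\le Cr\,\Theta(z,R).$$

*Proof.* Put $T^\pm(s)=s^2\mu^\pm(B(z,s))/m(B(z,s))$. By Lemma 2.4(a) and the definition of $Z_L$,
$$T^+(s)\le CM^+(z,10s),\qquad T^+(s)\le CT^-(5s)\le CM^-(z,10s).$$
Taking the geometric mean and using (4.1), we get $T^+(s)\le Cs\,\Theta(z,R)$ whenever $10s\le R$.

For $k\ge0$, let $B^k=B(z,2^{1-k}r)$ and $H_k=H^{B^k}u^+$. The function $H_k-H_{k+1}$ is nonnegative and harmonic in $B^{k+1}$. Therefore
$$H_k(z)-H_{k+1}(z)\le C\,(H_k-u^+)_{B^{k+2}}\le C\,T^+(2^{1-k}r)\le C2^{-k}r\,\Theta(z,R).$$
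Also $H_k(z)\le M^+(z,2^{1-k}r)\to0$. Summing over $k$ and applying Harnack's inequality gives
$$M^+(z,r)\le CH_0(z)\le Cr\,\Theta(z,R).$$
The other sign is symmetric. ∎

### 4.2. Nondegeneracy

**Proposition 4.2.** *For $\mu_0$-a.e. $z$, we have $\inf_{0<r\le1}\Theta(z,r)>0$.*

*Proof.* Suppose not. By (4.1), Lemma 4.1 and Egorov's theorem, there are $L$ and a compact set $F\subset Z_L$ with $\mu^+(F)>0$ such that
$$M^+(y,r)/r\to0\quad\text{as }r\to0,\text{ uniformly in }y\in F.\tag{4.2}$$
Write $u=u^+$, $\mu=\mu^+$ and $\rho=\operatorname{dist}(\cdot,F)$.

**Step 0: choice of scale.** By Lemma 2.6, there is $z\in F$ with
$$\mu(B(z,r)\setminus F)=o\big(\mu(B(z,5r))\big),\qquad\limsup_{r\to0}\frac{\mu(B(z,r))}{m(B(z,r))}>0.$$
Lemma 4.1 then gives $\limsup_{r\to0}\Theta(z,r)/r>0$. Hence there is a sequence of scales $R\to0$ with
$$\Theta(z,10^4R)\le10^8\,\Theta(z,R),$$
since otherwise iteration would give $\Theta(z,r)=O(r^2)$.

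For each such $R$, divide the metric by $R$. Multiply $m$ by a constant, and both $u^\pm$ by a common constant, so that $m(B(z,1))=\Theta(z,1)=1$. We keep the same notation. The curvature bound is now $KR^2$. The preceding estimates are invariant under these changes, with the upper limits on radii multiplied by $1/R$.

For $y\in F\cap B(z,10^3)$ we have $\Theta(y,5000)\le2\,\Theta(z,10^4)\le C$. Lemma 4.1 therefore gives
$$u^\pm\le C\rho\ \text{ on }B(z,200),\qquad\mu(B(z,50))\le C.\tag{4.3}$$
By the choice of $z$,
$$\varepsilon:=\mu(B(z,10)\setminus F)\to0\quad\text{as }R\to0.$$

Fix a small $\delta>0$, to be chosen at the end in terms of $N$ and $L$. Constants with a subscript $\delta$ may depend on $\delta$, and the others do not. The notation $o(1)$ refers to $R\to0$ with $\delta$ fixed.

**Step 1: a touching ball.** Since $\Theta(z,1)=1$, (4.3) provides $x_*\in\Omega^+\cap B(z,1)$ with $u(x_*)\ge c$. Then $\rho_*:=\rho(x_*)$ lies in $[c,1)$. Let $y\in F$ be a nearest point to $x_*$. Along a geodesic from $y$ to $x_*$, let $\xi_s$ be the point at distance $s$ from $y$. Then
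$$\rho(\xi_s)=s,\qquad B(\xi_s,s)\subset B_*:=B(x_*,\rho_*)\subset B(z,2)\setminus F.$$

Put $H=H^{B_*}u$. By Lemma 2.4, $H\le C$ in $B_*$ and $\int_{B_*}(H-u)\le C\varepsilon$. By Harnack's inequality, $H\ge c$ on $\frac34B_*$.

For large $q=q(N)$, (F4) shows that $d_{x_*}^{-q}-\rho_*^{-q}$ is subharmonic in $B_*\setminus\{x_*\}$. Comparison on $B_*\setminus\frac12B_*$ gives $H(\xi_s)\ge c_1s$ for $0<s\le\rho_*/2$. On the other hand, $H(\xi_s)\le C(H)_{B(\xi_s,s/2)}$. Thus, uniformly for $s$ in compact subsets of $(0,\delta]$,
$$c_1s\le H(\xi_s)\le CM^+(y,2s)+o(1)\le C_1s+o(1).\tag{4.4}$$

**Step 2: the outer boundary has small harmonic measure.** By (4.4) and Lemma 4.1, for small $R$,
$$c\delta\le M^+(y,2\delta)\le C\delta\,\Theta(y,40\delta).$$
Since $M^+(y,40\delta)\le C\delta$, it follows that $M^-(y,40\delta)\ge c\delta$.

Let $D=\Omega^+\cap B(y,1)$. Choose $\zeta\in\mathrm{Lip}_c(B(y,1))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(y,1/2)$, and put $v=1-H^D\zeta$. Then $0\le v\le1$. In $B(y,1/2)$, we have $vu^-=0$, and $v$ is subharmonic by Lemma 2.5. Applying Proposition 3.3(a) to $v$ and $u^-$ gives $M^-(y,40\delta)\sup_{B(y,40\delta)}v\le C\delta^2$. Hence
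$$v\le C\delta\quad\text{on }B(y,40\delta).\tag{4.5}$$

**Step 3: a regularized gradient.** Take the Whitney balls for $F$, and let $\mathcal J$ be the set of $j$ for which $2B_j$ meets $B(y,1)$. For $j\in\mathcal J$ we have $20B_j\subset B(z,10)\setminus F$, so
$$\sum_{j\in\mathcal J}\mu(20B_j)\le C\varepsilon.\tag{4.6}$$
Put $h_j=H^{10B_j}u$. By (4.3) and (F2), $|\nabla h_j|\le C$ on $5B_j$.

Let $\kappa>0$ be a constant independent of $\delta$, to be fixed in Step 4, and define
$$g_j=(|\nabla h_j|^2-\kappa)^+,\qquad g=\sum_{j\in\mathcal J}\eta_jg_j.$$
By (4.2) and (F2), $g_j=0$ on $5B_j$ whenever $r_j$ is sufficiently small. The sum is therefore finite. Thus $g\in W^{1,2}(X)$, $0\le g\le C$, and $g$ vanishes near $F$. By (F2) and Kato's inequality,
$$\Delta g_j\ge-CR^2\quad\text{in }5B_j.\tag{4.7}$$

Suppose $j,k\in\mathcal J$ and $2B_j\cap2B_k\ne\emptyset$. By (2.2) and Lemma 2.4, $h_j-h_k$ is harmonic in $4B_k$, and its $L^1$ norm there is at most $Cr_k^2\mu(20B_k)$. By (F2),
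$$|g_j-g_k|\le C\,\frac{r_k\,\mu(20B_k)}{m(B_k)}\quad\text{on }2B_j\cap2B_k.\tag{4.8}$$

**Step 4: a set where $u$ and $g$ are both large.** Let $\theta=c_1/(4C_1)$. By (4.4), for small $R$,
$$H(\xi_\delta)-H(\xi_{\theta\delta})\ge c_1\delta/2.$$
So there is $s\in[\theta\delta,\delta]$ such that $\sup|\nabla H|\ge c_1/2$ on every neighborhood of $\xi_s$. Put $B'=B(\xi_s,s/2)$. Applying (F2) to $H$ minus its mean, and then the Poincaré inequality, we obtain
$$(|\nabla H|^2)_{B'}\ge c_2,$$
where $c_2>0$ is independent of $\delta$. We fix $\kappa=c_2/2$.

On $B'$ we have $H\ge c_\delta$ by Harnack's inequality, and $|\nabla H|\le C_\delta$ by (F2). If $2B_j$ meets $B'$, then $s/204\le r_j\le s/65$, and so $10B_j\subset B_*$. In that case, both $h_j$ and $H$ are within $C\varepsilon$ of $u$ in $L^1(10B_j)$, whence $|\nabla h_j-\nabla H|=o(1)$ on $2B_j$. Consequently
$$g\ge|\nabla H|^2-\kappa-o(1)\quad\text{on }B'.$$

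Let $E=\{x\in B'\cap\Omega^+:u(x)>H(x)/2\}$. Then $m(B'\setminus E)=o(1)$, while $m(B')\ge c_\delta$. Therefore, for small $R$,
$$E\subset D\cap B(y,2\delta),\quad m(E)\ge c_\delta,\quad u\ge c_\delta\text{ on }E,\quad\int_Eg\ge\frac{c_2}4\,m(E).\tag{4.9}$$

**Step 5: testing against a Green potential.** Let $\psi\in W_0^{1,2}(D)$ solve $-\Delta\psi=\mathbf 1_E$ in $D$. By (F1), $0\le\psi\le C$. Choose $b\le C_\delta$ such that $bu>\psi$ on $E$. The function $(\psi-bu)^+$ belongs to $W_0^{1,2}(D)$ and vanishes on $E$, and $u$ is harmonic in $D$. Using it as a test function gives
$$\psi\le bu\le C_\delta\,\rho.\tag{4.10}$$
Testing the equation for $\psi$ with $g-H^Dg$ gives
$$\int_Eg=\int_EH^Dg+\int\nabla\psi\cdot\nabla g.\tag{4.11}$$

*The first term.* Choose a Lipschitz function $\phi$ with $0\le\phi\le1$, equal to $0$ on $F$ and to $1$ on $\operatorname{supp}g$. Then $g\le C(1-\zeta)+C\zeta\phi$. Hence $H^Dg\le Cv+Ch$, where $h=H^D(\zeta\phi)$ is a nonnegative element of $W_0^{1,2}(B(y,1))$.

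Apply Lemma 2.5 to $w=bu-\psi$, which satisfies $\Delta w=\mathbf 1_E$ in $D$ and is positive on $E$. Since $h$ and $u$ are harmonic in $D$, and $\psi,\,h-\zeta\phi\in W_0^{1,2}(D)$, we get
$$\int_Eh\le-\int\nabla w\cdot\nabla h=-b\int\nabla u\cdot\nabla(\zeta\phi)=b\int\zeta\phi\,d\mu\le C_\delta\,\varepsilon.$$
Together with (4.5), this yields
$$\int_EH^Dg\le C\delta\,m(E)+C_\delta\,\varepsilon.\tag{4.12}$$

*The second term.* The Leibniz rule and an integration by parts give
$$\int\nabla\psi\cdot\nabla g=\sum_{j\in\mathcal J}\int\nabla(\eta_j\psi)\cdot\nabla g_j+\int W,\qquad W=\sum_{j\in\mathcal J}g_j\,(2\nabla\psi\cdot\nabla\eta_j+\psi\Delta\eta_j).$$
By (4.7), the first sum is at most $CR^2$.

The function $W$ vanishes a.e. outside $B(y,1)\setminus F$, and $\sum_{j\in\mathcal J}\eta_j=1$ on that set. On its intersection with $B_k$, we may therefore replace each $g_j$ by $g_j-g_k$ without changing $W$. By (4.8),
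$$\int_{B_k}|W|\le C\mu(20B_k)\,\big(|\nabla\psi|+\psi/r_k\big)_{B_k}.$$
By (4.10), $\psi\le C_\delta r_k$ on $2B_k$. Let $\zeta_k$ be the cutoff from (F3) for $B_k$. Testing the equation for $\psi$ with $\zeta_k^2\psi\in W_0^{1,2}(D)$ gives
$$\int_{B_k}|\nabla\psi|^2\le4\int\psi^2|\nabla\zeta_k|^2+2\int\zeta_k^2\psi\le C_\delta\,m(B_k).$$
Hence $\int_{B_k}|W|\le C_\delta\,\mu(20B_k)$. Summing with (4.6), we obtain
$$\int\nabla\psi\cdot\nabla g\le CR^2+C_\delta\,\varepsilon.\tag{4.13}$$

Combining (4.9) and (4.11)–(4.13), and dividing by $m(E)\ge c_\delta$, gives
$$c_2/4\le C\delta+o(1).$$
Choosing $\delta$ small and then letting $R\to0$ yields a contradiction. ∎

## 5. Reduction to sets of finite perimeter

**Proposition 5.1.** *Under Assumption 2.3, $\mu_0$ is concentrated on countably many Borel sets $G_\ell$, for each of which there is a set $A_\ell$ of finite perimeter such that*

- (a) *$\mu_0\ll\mathcal H^h$ on $G_\ell$;*
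- (b) *$G_\ell\subset\partial^*A_\ell$, and both $A_\ell\setminus\Omega^+$ and $X\setminus(A_\ell\cup\Omega^-)$ have density zero at every point of $G_\ell$.*

*Proof.* For an integer $\ell\ge20$, let $F_\ell$ be the set of $z\in\Gamma$ such that, for all $0<r\le1/\ell$ and all $x\in B(z,200r)$,
$$r/\ell\le M^\pm(z,r)\le\ell r,\qquad\sup_{B(x,r)}(u^++u^-)\ge r/\ell.\tag{5.1}$$
These sets are compact. Their union carries $\mu_0$, by Lemma 4.1, Proposition 4.2 and Proposition 3.3(b). Fix a nonempty $F=F_\ell$, put $r_*=10^{-3}/\ell$, and allow constants to depend on $\ell$ and $\mu^\pm(X)$.

**Step 1: density estimates.** We claim that, for $z\in F$ and $r\le r_*$,
$$m(\Omega^\pm\cap B(z,r))\ge c\,m(B(z,r)),\qquad c\le\frac{r\,\mu^\pm(B(z,r))}{m(B(z,r))}\le C.\tag{5.2}$$
The first inequality follows from (5.1) and the mean value inequality in (F1). The last follows from Lemma 2.4.

For the middle one, Harnack's inequality gives $H^{B(z,r)}u^\pm\ge cr$ on $B(z,r/2)$. Since $u^\pm=0$ on $\Omega^\mp$, Lemma 2.4 yields
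$$cr\,m(\Omega^\mp\cap B(z,r/2))\le Cr^2\mu^\pm(B(z,r)),$$
and the claim follows.

The upper bound in (5.2) implies that $\mu^\pm\ll\mathcal H^h$ on $F$. The lower bound, summed over a maximal $r$-separated subset of $F$, implies that
$$m(\{\rho<r\})\le Cr\qquad\text{for }r\le r_*,\tag{5.3}$$
where $\rho=\operatorname{dist}(\cdot,F)$. In particular, $m(F)=0$.

**Step 2: signs for the Whitney balls.** Consider the Whitney balls for $F$ with $\rho(x_j)\le r_*$. By (5.1), for each of them we can choose a sign $s(j)$ with $M^{s(j)}(x_j,r_j)\ge r_j/(2\ell)$. Harnack's inequality gives $H^{10B_j}u^{s(j)}\ge cr_j$ on $8B_j$. By Lemma 2.4,
$$m(8B_j\setminus\Omega^{s(j)})\le Cr_j\,\mu^{s(j)}(10B_j).\tag{5.4}$$

Call $j$ *mixed* if $s(j)=+$ and $2B_j$ meets some $2B_k$ with $s(k)=-$. Since $\Omega^\pm$ are disjoint, (2.2) then gives
$$B_j\subset(8B_j\setminus\Omega^+)\cup(8B_k\setminus\Omega^-).$$
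Thus (5.4) and bounded overlap imply
$$\sum_{j\text{ mixed}}\frac{m(B_j)}{r_j}\le C\sum_j(\mu^++\mu^-)(20B_j)<\infty.\tag{5.5}$$

**Step 3: construction of $A_\ell$.** Let $0\le\chi\le1$ be a Lipschitz function of $\rho$ that equals $1$ for $\rho\le r_*/4$ and $0$ for $\rho\ge r_*/2$. On $X\setminus F$, define
$$f=\chi\sum_{s(j)=+}\eta_j.$$
In $\{0<\rho<r_*/2\}$, the sum is locally constant outside the balls $2B_j$ with $j$ mixed. Hence $\int_{X\setminus F}|\nabla f|<\infty$, by (5.5).

The Lipschitz functions $f\min(1,(\rho/r-1)^+)$ converge to $f$ in $L^1$ as $r\to0$. By (5.3), their gradients stay bounded in $L^1$. Therefore $f\in BV(X)$. By the coarea formula [Mi], there is $t\in(0,1)$ such that $A_\ell=\{f>t\}$ has finite perimeter.

**Step 4: density points.** Let $G_\ell$ be the set of $z\in F$ at which
$$(\mu^++\mu^-)(B(z,r)\setminus F)=o\big(m(B(z,r))/r\big).$$
By Lemma 2.6 and (5.2), $\mu_0(F\setminus G_\ell)=0$. Property (a) was proved in Step 1.

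Let $z\in G_\ell$, and let $B=B(z,r)$ with $r$ small. On $B\setminus F$ we have $f=\sum_{s(j)=+}\eta_j$ and $1-f=\sum_{s(j)=-}\eta_j$. By (5.4),
$$\begin{aligned}t\,m\big((B\cap A_\ell)\setminus\Omega^+\big)+(1-t)\,m\big(B\setminus(A_\ell\cup\Omega^-)\big)&\le\sum_{2B_j\cap B\ne\emptyset}m(2B_j\setminus\Omega^{s(j)})\\&\le Cr\,(\mu^++\mu^-)(2B\setminus F)=o(m(B)).\end{aligned}$$
This proves the density assertion in (b). Since $\Omega^\pm$ are disjoint, $\Omega^+\setminus A_\ell$ and $\Omega^-\cap A_\ell$ also have density zero at $z$. Both $\Omega^\pm$ have positive lower density there by (5.2), so $z\in\partial^*A_\ell$. ∎

## 6. Proof of Theorem 1.1

Let $\Omega^\pm$ be arbitrary disjoint domains, and let $\Omega_k^\pm$ be the component of $\Omega^\pm\cap B(x^\pm,k)$ containing $x^\pm$. After a rescaling of the metric, each pair $\Omega_k^\pm$ satisfies Assumption 2.3. By the definition of $\omega^\pm$, the measure $\omega^+\wedge\omega^-$ is an increasing limit of measures bounded above by $\omega^{x^+}_{\Omega_k^+}\wedge\omega^{x^-}_{\Omega_k^-}$.

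Apply Proposition 5.1 to each pair, obtaining sets $G_{k,\ell}$ and $A_{k,\ell}$, and put
$$G_0=\bigcup_{k,\ell}\big(G_{k,\ell}\cap\mathcal FA_{k,\ell}\big).$$
By Proposition 5.1 and Theorem 2.2, $G_0$ is $(n-1)$-rectifiable, $\mathcal H^{n-1}|_{G_0}$ is $\sigma$-finite, and
$$\omega^+\wedge\omega^-\ll\mathcal H^{n-1}|_{G_0}.\tag{6.1}$$

Let $z\in G_{k,\ell}\cap\mathcal FA_{k,\ell}$, and write $A=A_{k,\ell}$. Since $\Omega_k^\pm\subset\Omega^\pm$, the sets $A\setminus\Omega^+$ and $X\setminus(A\cup\Omega^-)$ have density zero at $z$. By disjointness, $\Omega^+$ agrees with $A$, and $\Omega^-$ with $X\setminus A$, up to sets of density zero at $z$. Theorem 2.2 now gives (ii) at every point of $G_0$. In particular, $G_0\subset\partial\Omega^+\cap\partial\Omega^-$.

Take the Lebesgue decompositions
$$\omega^\pm=f^\pm\,\mathcal H^{n-1}|_{G_0}+\omega_s^\pm,$$
and a Borel set $Y$ that carries both $\omega_s^\pm$ and satisfies $\mathcal H^{n-1}(Y\cap G_0)=0$. Define
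$$G=\big(G_0\cap\{f^+>0\}\cap\{f^->0\}\big)\setminus Y,\qquad S=(\partial\Omega^+\cap\partial\Omega^-)\setminus G.$$
Then (i) holds. By (6.1), $\omega^+\wedge\omega^-=\min(f^+,f^-)\,\mathcal H^{n-1}|_{G_0}$, and this measure is concentrated on $G$. This is (iii). ∎

*Proof of Corollary 1.2.* The measures $\omega^\pm$ are mutually singular on $X\setminus G$, so $E\cap G$ is the required subset.

For three domains, a set of mutual absolute continuity with positive measure would contain a point lying in the sets $G$ of all three pairs. By (ii), each of the three disjoint domains would have density $1/2$ at that point, which is impossible. ∎
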